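# Hirota equations for toric Calabi–Yau threefolds, cluster integrable systems, and rational reductions of 2D Toda

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a discrete Fourier transform of the equivariant total descendant potential of any smooth semi-projective toric Calabi–Yau threefold is a tau function of the multi-component KP hierarchy. We deduce that topological string partition functions solve the deautonomized discrete flows of the cluster integrable system of every Newton polygon, as conjectured by Bershtein, Gavrylenko and Marshakov. We also prove, in all genera, the conjecture of Brini, Carlet, Romano and Rossi on rational reductions of 2D Toda.

## 1. Introduction

### Known results

**Cluster integrable systems.** A convex lattice polygon $\Delta$ determines both a cluster integrable system [GK] and a toric Calabi–Yau threefold. Bershtein, Gavrylenko and Marshakov [BGM1, BGM2] conjectured that the deautonomized discrete flows of the former are solved by Fourier series of topological string partition functions of the latter. Such formulas are proved for particular polygons, notably in the $q$-Painlevé cases of [JNS, MN, BS]. Fock [Fo] solved the autonomous case by theta functions. Semenyakin [Se] proposed an approach to general $\Delta$ and recorded that no proof was available. I know of no later proof.

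**Rational reductions of 2D Toda.** Brini, Carlet, Romano and Rossi [BCRR, Conjecture 3.2] conjectured that the descendant potential of a toric tree $Y_{a,b}$ is a tau function of the $m$-generalized rational reduction of bidegree $(a,b)$. They verified this in genus at most one. The case $a=b=1$, $m=0$ is Brini's Ablowitz–Ladik conjecture for the resolved conifold [Br]. For that case, Alim and Saha [AS] treated primary invariants, and Xiong, Yu and Zhou [XYZ] recently identified the all-genus descendant theory with that of $\mathbb P^1$.

**KP integrability.** Aganagic, Dijkgraaf, Klemm, Mariño and Vafa [ADKMV] predicted that open partition functions become multi-component KP tau functions after summing over fermion fluxes, and that these fluxes shift the Kähler parameters. The fermionic statement follows from [DZ, WYZ1]. Wang, Yang and Zhou [WYZ2] identified the flux sectors with Gromov–Witten potentials for diagrams with one loop. Related results for triple Hodge integrals and topological recursion are in [Al, GJZ, ABDKS].

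### What is new

Theorem A allows any number of loops, arbitrary charges on the legs and arbitrary descendant insertions. It identifies every flux sector with an explicit translate of a single Gromov–Witten potential. This yields the cluster conjecture for every polygon (Theorem B), and the rational reduction conjecture in all genera for all $a,b\ge1$ and $m\ge0$ (Theorem C).

All identities are between formal series in the Novikov variables. We do not treat convergence, orbifolds, or cluster automorphisms other than those generated by spider moves.

### Method

We use the idea of Milanov's proof of the equivariant Toda conjecture [Mi], which builds on Givental [G2]. The Hirota integrand is a meromorphic form on the equivariant mirror curve. Givental's formula and the Witten–Kontsevich theorem kill its residues at the critical points of the superpotential. The residue theorem then gives a bilinear identity at the punctures.

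Our mirror curves have arbitrary genus, so we apply this argument to one pair of pants at a time. We then glue, using a bosonic form of the gluing principle of [ADKMV, DZ].

## 2. Statements

### 2.1. Geometry

Fix a regular unimodular triangulation of $\Delta$. Let $X$ be the associated threefold and $\mathbb T\cong(\mathbb C^*)^2$ the torus preserving its volume form. Let $K$ be the fraction field of $H^*_{\mathbb T}(\mathrm{pt};\mathbb C)$.

- A point $\alpha\in I=\Delta\cap\mathbb Z^2$ gives a divisor class $D_\alpha\in H^2_{\mathbb T}(X)$, and $\sum D_\alpha=0$.
- A triangle $v$ gives a fixed point and an idempotent $1_v\in H:=H^*_{\mathbb T}(X)\otimes K$.
- An interior edge $e$ gives a compact curve $C_e$ with normal bundle $\mathcal O(\gamma_e)\oplus\mathcal O(-2-\gamma_e)$, where $\gamma_e\ge-1$.

A *flag* is a side of a triangle, oriented counterclockwise. Number the vertices of $v$ counterclockwise as $\alpha_1,\alpha_2,\alpha_3$, with indices mod 3. Flag $j$ runs from $\alpha_{j+1}$ to $\alpha_{j-1}$ and has tangent weight $w_j=D_{\alpha_j}|_v$. The $w_j$ are pairwise linearly independent and sum to zero. Put $E=E_v=w_1w_2w_3$. The flags on $\partial\Delta$ are the *legs*, numbered $1,\dots,L$ counterclockwise. The other flags are *inner*.

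Let $M=\mathbb Z^I/\mathbb Z(1,\dots,1)$. For $m\in M$ and a flag $\varphi$, put
$$D_m=\sum m_\alpha D_\alpha,\qquad n_\varphi(m)=m_{\mathrm{head}(\varphi)}-m_{\mathrm{tail}(\varphi)},\qquad \partial m=(n_\ell(m))_{\ell=1}^L.$$
Write $|n|=\sum n_\ell$, so that $|\partial m|=0$. Define
$$y_e=(\sqrt{-1})^{\gamma_e}Q^{[C_e]/2},\qquad W(m)=\prod_e y_e^{\,n_e(m)^2},$$
where $n_e$ refers to either flag of $e$.

### 2.2. The potential

The total descendant potential, defined by localization, is
$$\mathcal D(u)=\exp\sum_{g,n,\beta}\frac{(-1)^{g-1}\hbar^{2g-2+n}Q^\beta}{n!}\langle u(\psi),\dots,u(\psi)\rangle_{g,n,\beta},\qquad u\in H[z].$$
This is the usual potential at the point $\hbar u$, with genus parameter $\epsilon^2=-\hbar^2$. Put $q=\exp\hbar$.

For a flag $j$ of $v$ and $d\ge1$, introduce a variable $p_{j,d}$ and set
$$\kappa_{j,d}=\frac d{w_j},\qquad b_{j,d}=\frac1{(d-1)!}\prod_{k=1}^{d-1}\Big(\frac{dw_{j-1}}{w_j}+k\Big),$$
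$$c_{j,d}=-\frac{E\,b_{j,d}}{w_j^2},\qquad \xi_{j,d}(z)=\frac{c_{j,d}}{1-\kappa_{j,d}z}.$$
Replacing $w_{j-1}$ by $w_{j+1}$ multiplies $b_{j,d}$ by $(-1)^{d-1}$. The unstable genus zero terms are
$$\Phi_v(u;p)=-\frac1E\left[\sum_{j,d}c_{j,d}p_{j,d}\Big(\frac1{\hbar\kappa_{j,d}^2}+\frac{u(-1/\kappa_{j,d})}{\kappa_{j,d}}\Big)+\frac12\sum_{i,d,j,d'}\frac{c_{i,d}c_{j,d'}p_{i,d}p_{j,d'}}{\kappa_{i,d}+\kappa_{j,d'}}\right].$$
Setting the variables of inner flags to zero, define
$$G(u;p)=\exp\Big(\sum_v\Phi_v(u|_v;p)\Big)\,\mathcal D\Big(u+\sum_{\ell,d}p_{\ell,d}\,\xi_{\ell,d}\,1_{v(\ell)}\Big)\in K((\hbar))[[Q,p]].$$
To interpret this, note that by localization a correlator containing $1_v/(1-\kappa\psi)$ is rational in $\kappa$. Its poles are simple and lie at points $-d'/w_\varphi$, with $\varphi$ an inner flag of $v$. It can therefore be evaluated at $\kappa_{\ell,d}$.

### 2.3. The Hirota equations

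Let $[t]_j$ be the vector with entry $t^d$ in position $(j,d)$ for all $d\geq 1$, and zero elsewhere. Put
$$\Gamma_j^\pm(t)F=\exp\Big(\pm\sum_d p_{j,d}\frac{t^{-d}}d\Big)F(p\mp[t]_j).$$
An *$L$-component KP tau function* [KL] is a family of power series $\tau(n;p)$, $n\in\mathbb Z^L$, vanishing unless $|n|=0$, such that
$$\sum_{j=1}^L(-1)^{N_1+\dots+N_{j-1}}\operatorname*{Res}_{t=0}t^{N_j}\,\Gamma_j^+(t)\tau(n'-\mathbf e_j;p')\;\Gamma_j^-(t)\tau(n''+\mathbf e_j;p'')\,dt=0\tag{1}$$
for all $n',n''$, where $N=n''-n'$.

Let $\chi$ be any character of $M$ with values in a field containing $K((\hbar))$.

**Theorem A.** *For every $u\in H[z]$,*
$$\tau(n;p)=\sum_{m\in M,\ \partial m=n}\chi(m)\,W(m)\,G(u+D_m;p)$$
*is an $L$-component KP tau function.*

The sum converges $Q$-adically, since the degree of $W(m)$ with respect to an ample class is positive definite in the interior values of $m$.

### 2.4. Cluster integrable systems

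Let $Z(Q)=\exp\sum_{g,\,\beta\ne0}(-\hbar^2)^{g-1}\langle\,\rangle_{g,0,\beta}Q^\beta$ be the topological string partition function. Write $Qq^D$ for the substitution $Q^\beta\mapsto q^{D\cdot\beta}Q^\beta$. Using the equivariant integral, put
$$\mathcal T(n)=\sum_{\partial m=n}\chi(m)\,W(m)\,q^{-\frac16\int_XD_m^3}\,Z(Qq^{D_m}).$$

Consider a minimal bipartite graph on the torus with Newton polygon $\Delta$. Its zig-zag paths are labelled by the legs, respecting homology classes and cyclic order. The *discrete Abel map* $\mathbf d$ sends faces and vertices of the universal cover to $\mathbb Z^L$. We use these standard properties [GK, Fo, BCT].

1. We have $|\mathbf d(f)|=0$ on faces. If an edge from a white vertex $\mathsf w$ to a black vertex $\mathsf b$ separates faces $f,f'$, then for some $i\ne j$,
$$\mathbf d(f)=\mathbf d(\mathsf w)+\mathbf e_i,\quad \mathbf d(f')=\mathbf d(\mathsf w)+\mathbf e_j,\quad \mathbf d(\mathsf b)=\mathbf d(\mathsf w)+\mathbf e_i+\mathbf e_j.$$
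2. Deck translations correspond to linear functions $\lambda:\mathbb Z^2\to\mathbb Z$, and add $\partial\lambda$ to $\mathbf d$.
3. A spider move replaces a face label $n+\mathbf e_i+\mathbf e_k$ by $n+\mathbf e_j+\mathbf e_l$, with $i,j,k,l$ distinct and in cyclic order. The four neighbouring labels are $n+\mathbf e_i+\mathbf e_j$, $n+\mathbf e_j+\mathbf e_k$, $n+\mathbf e_k+\mathbf e_l$ and $n+\mathbf e_l+\mathbf e_i$.

Following Fock's ansatz, give the edge between $f$ and $f'$ the weight $1/\big(\mathcal T(\mathbf d(f))\mathcal T(\mathbf d(f'))\big)$. Let $\mathsf X_f$ be the alternating product of the weights around $f$.

**Theorem B.** *(i) For $|n|=-2$ and $i<j<k<l$, write $\mathcal T_{ij}=\mathcal T(n+\mathbf e_i+\mathbf e_j)$. Then*
$$\mathcal T_{ik}\mathcal T_{jl}=\mathcal T_{ij}\mathcal T_{kl}+\mathcal T_{il}\mathcal T_{jk}.$$

*(ii) Let $\chi$ take independent indeterminate values on a basis of $M$. Then the $\mathsf X_f$ are well defined and doubly periodic, and their product over the faces of the torus is $q^{\pm1}$, according to orientation. Under every spider move they transform by cluster mutation.*

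In [BGM1], deautonomization means replacing the constraint $\prod\mathsf X_f=1$ by $\prod\mathsf X_f=q$. The discrete flows are compositions of spider moves and relabellings. So Theorem B solves all these flows, for every $\Delta$.

The solution involves $q$, the $|I|-3$ Kähler parameters, and one Fourier parameter for each interior point. Their number is $2\operatorname{Area}\Delta$, the dimension of the cluster variety. We do not prove that every solution arises in this way.

### 2.5. Rational reductions

Let $a,b\ge1$, and let $\Delta$ have vertices $(0,0),(a,0),(b,1),(0,1)$. Its triangulations give the toric trees $Y_{a,b}$. Denote the right and left legs by $+$ and $-$.

For a linear function $\lambda$ on $\mathbb Z^2$, the class $D_\lambda$ is a scalar $\bar\lambda\in K$. Let $\lambda_1,\lambda_2$ be the coordinate functions, and put $\mu=\bar\lambda_1/\bar\lambda_2-b$. Let $\Lambda^\rho$ be the shift $u\mapsto u+\rho\bar\lambda_2\cdot1$.

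Put $\gamma=-\prod_ey_e^2$. Define $\mathcal G(u;p,\bar p)$ from $G$ by setting $p_{+,d}=p_d$, $p_{-,d}=\gamma^{-d}\bar p_d$, and all other times to zero.

**Theorem C.** *The function $\mathcal G$ is a 2D Toda tau function with times $p_d/d$, $\bar p_d/d$ and lattice shift $\Lambda$. Its Lax operators satisfy*
$$L_1^{a+\mu}=\Lambda^\mu AB^{-1},\qquad L_2^{b+\mu}=c\,BA^{-1}\Lambda^{-\mu},$$
*where*
$$A=\Lambda^a+\alpha_{a-1}\Lambda^{a-1}+\dots+\alpha_0,\qquad B=1+\beta_1\Lambda^{-1}+\dots+\beta_b\Lambda^{-b},$$
*and $c$ is a signed monomial in $Q$. For $u\in H^*_{\mathbb T}(X)[z]$, the statement specializes to every integer value $\mu\ge0$.*

Rescaling $L_2$ and its times removes $c$. For $\mu=m$, these are the defining equations of the $m$-generalized rational reduction in [BCRR]. All descendant variables remain free through $u$.

## 3. The residue at a critical point

Work over a field of characteristic zero. Let
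$$Z_0(U)=\exp\sum_{2g-2+n>0}\frac{\eta^{2g-2+n}}{n!}\int_{\overline{\mathcal M}_{g,n}}\prod_iU(\psi_i),\qquad U=\sum U_kz^k.$$
Each coefficient of $\eta$ is a polynomial in the $U_k$.

Let $r(z)=\sum r_jz^j$ satisfy $r_0=1$ and $r(z)r(-z)=1$. Define
$$\sum C_{kl}z^ky^l=\frac{1-r(z)r(y)}{z+y},\qquad \sum T_kz^k=z(1-r(z)),$$
$$\mathcal R=\exp\Big(\tfrac12\sum C_{kl}\partial_{U_k}\partial_{U_l}+\eta^{-1}\sum T_k\partial_{U_k}\Big),\qquad Z_r(u)=(\mathcal RZ_0)(ru).$$
This is Givental's action [G1]. To make sense of it, and of the conjugation below, replace $r(z)$ by $r(\rho z)$ and expand in $\rho$. By dimension, $Z_r$ is a power series in $\eta$ with coefficients polynomial in $\rho$ and $u$, so we may then set $\rho=1$.

Put $x=s^2/2$, $\nabla=-d/dx$, and $A_k=s^{2k+1}/(2k+1)!!$ for $k\ge-1$. Thus $\nabla A_k=-A_{k-1}$ for $k\ge0$.

**Lemma 1.** *Let $\xi_0=\theta_0+\varepsilon_0$, where $\theta_0=\sum_jr_jA_{j-1}$ and $\varepsilon_0$ is an even power series in $s$. Put $\xi=\sum_{k\geq0}z^k\nabla^k\xi_0$. Let $\omega=g(s)\,ds$, with $g$ an invertible power series, satisfy*
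$$d\log(\omega/dx)=(\mathrm{const}-\xi_0^2)\,dx.$$
*For a power series $f(s)$ with $f(0)=0$, put $\langle f\rangle=\operatorname{Res}_{s=0}\xi\,df$. Then*
$$\operatorname*{Res}_{s=0}\ \exp(f)\,Z_r(u+\langle f\rangle-\xi)\,Z_r(u+\xi)\,\omega=0$$
*identically in the coefficients of $u$ and $f$.*

*Proof.* Call a series *good* if its odd part in $s$ has no pole. Let $\phi=\sum z^k\nabla^k(1/s)$. The Witten–Kontsevich theorem [Ko], in Hirota form [G2], says that
$$\exp\Big(\sum_{k\ge0}(U_k'-U_k'')A_k\Big)Z_0(U'-\phi)Z_0(U''+\phi)$$
is good. Apply $\mathcal R$ in both $U'$ and $U''$, and commute it through the exponential. This produces the even invertible factor $\exp\sum C_{kl}A_kA_l$, which we discard. It replaces $Z_0$ by $\mathcal RZ_0$, and $\phi$ by
$$\Psi=\phi-\sum C_{kl}z^kA_l.$$
Apply the linear map $y^j\mapsto A_{j-1}$ to the identity $(z+y)\sum C_{kl}z^ky^l=1-r(z)r(y)$. The result is $(1-z\nabla)\Psi=r(z)\theta_0$. Hence $\Psi=r\theta$, where $\theta=\sum z^k\nabla^k\theta_0$.

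Put $\tilde A_k=\sum_jr_jA_{j+k}$, so that $\tilde A_{-1}=\theta_0$. Substituting $U=ru$ shows that
$$\exp\Big(\sum(u_k'-u_k'')\tilde A_k\Big)Z_r(u'-\theta)Z_r(u''+\theta)$$
is good. Each $\varepsilon_k=\nabla^k\varepsilon_0$ is an even power series. So the substitution $u_k'\mapsto u_k'-\varepsilon_k$, $u_k''\mapsto u_k''+\varepsilon_k$ preserves goodness, and
$$\exp\Big(\sum(u_k'-u_k'')\tilde A_k-2\sum\varepsilon_k\tilde A_k\Big)Z_r(u'-\xi)Z_r(u''+\xi)\tag{2}$$
is good.

By telescoping, $\nabla\sum_{k\geq0}\varepsilon_k\tilde A_k=-\varepsilon_0\theta_0$. The hypothesis on $\omega$ therefore shows that $-2\sum\varepsilon_k\tilde A_k$ is the odd part of $\log g$.

Since $\Psi-\phi$ is regular, $\operatorname{Res}\Psi\,dA_l=z^l$. Hence $\operatorname{Res}\theta\,d\tilde A_l=z^l$, and the odd part of $f$ is $\sum\langle f\rangle_k\tilde A_k$.

Take $u'=u+\langle f\rangle$ and $u''=u$. The form in the lemma is then (2) times an even power series times $ds$, so its residue vanishes. ∎

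## 4. One fixed point

Fix a triangle $v$. With $\mathbb E$ the Hodge bundle, put $h_g(w)=\sum_i(-1)^ic_i(\mathbb E)w^{g-i}$ and
$$Z_v(u)=\exp\sum_{2g-2+n>0}\frac{(-1)^{g-1}\hbar^{2g-2+n}}{n!\,E}\int_{\overline{\mathcal M}_{g,n}}\prod_{j=1}^3h_g(w_j)\prod_iu(\psi_i).$$
Mumford's formula, in the form given in [FP, G1], says that $Z_v(u)=Z_r(u/\sqrt{-E})$, where $\eta=\hbar\sqrt{-E}$ and
$$r(z)=\exp\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}\sum_{j=1}^3\Big(\frac z{w_j}\Big)^{2k-1}.\tag{3}$$
Write $p\cdot\xi=\sum p_{j,d}\xi_{j,d}$, and define
$$V_v(u;p)=\exp(\Phi_v(u;p))\,Z_v(u+p\cdot\xi).$$

### 4.1. The mirror curve

Choose $a_1,a_2,a_3\in K$ with $w_j=a_{j+1}-a_{j-1}$. They are unique up to a common translation, and
$$\sum_jn_j(m)\,a_j=D_m|_v.\tag{4}$$
On the line with coordinate $\zeta$, put $Y_j=w_j(\zeta-a_j)$. Then $\sum Y_j=0$. The superpotential $x=-\sum w_j\log Y_j$ satisfies
$$dx=\frac{E\,d\zeta}{(\zeta-a_1)(\zeta-a_2)(\zeta-a_3)}.$$
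Its only critical point is $\zeta=\infty$. Near that point write $x-x(\infty)=s^2/2$, choosing the sign of $s$ so that $\zeta/\sqrt{-E}=1/s+O(1)$.

**Lemma 2.** *The odd part of $\zeta/\sqrt{-E}$ is $\sum r_jA_{j-1}$, with $r$ as in (3).*

*Proof.* Write the odd part as $\sum\tilde r_jA_{j-1}$. The $\tilde r_j$ are rational in the weights, so we may assume $w_1,w_2>0$.

In the coordinate $Y=-Y_1/Y_3$, we have $x=-w_1\log Y-w_2\log(1-Y)$ up to a constant. The form $(\zeta-a_3)dx$ is proportional to $dY/(Y(1-Y))$. Also
$$\int_{\mathbb R}\exp(-s^2/2z)A_{j-1}\,s\,ds=\sqrt{2\pi z}\,z^j.$$
Laplace's method therefore gives, as $z\to0^+$,
$$\frac{\Gamma(w_1/z)\Gamma(w_2/z)}{\Gamma((w_1+w_2)/z)}=\int_0^1\frac{Y^{w_1/z}(1-Y)^{w_2/z}}{Y(1-Y)}\,dY\sim C\exp(-C'/z)\sqrt z\,\sum\tilde r_jz^j.$$
Since $\tilde r_0=1$, Stirling's series gives $\tilde r=r$. ∎

At the puncture $a_j$ use the coordinate
$$t=y(1+y)^{w_{j+1}/w_j},\qquad y=Y_j/Y_{j-1}.$$
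Then $d\log t=-dx/w_j$, so $\nabla t^d=\kappa_{j,d}t^d$. Lagrange inversion gives $\log(1+y)=\sum_db_{j,d}t^d/d$. Direct differentiation gives $\nabla\log(1+y)=-w_j(\zeta-a_j)/E$. Therefore
$$\zeta=a_j+\sum_{d\ge1}c_{j,d}t^d,\qquad \xi:=\sum_{k\geq0}z^k\nabla^k\zeta=a_j+\sum_{d\ge1}\xi_{j,d}(z)t^d.\tag{5}$$
Each $\nabla^k\zeta$ is a polynomial in $\zeta$.

### 4.2. The vertex identity

**Proposition 3.** *For $u\in K[z]$, the family $\tau_v(n;p)=V_v(u+\sum n_ja_j;p)$, $|n|=0$, is a 3-component KP tau function.*

*Proof.* Let $|n'|=1$ and $|n''|=-1$, so that $|N|=-2$. Translate $\zeta$ and the $a_j$ so that $\sum N_ja_j=0$. Put $\hat u=u+\sum n_j'a_j=u+\sum n_j''a_j$. The form $\omega=\prod Y_j^{N_j}d\zeta$ then satisfies
$$d\log(\omega/dx)=\sum_j\frac{(N_j+1)\,d\zeta}{\zeta-a_j}=\Big(\frac{\zeta^2}E+\mathrm{const}\Big)dx.\tag{6}$$

*Step 1: a rational form.* Let $f_{i,d}(\zeta)$ be the principal part of $t^{-d}/d$ at $a_i$. By the residue theorem and (5), $\operatorname{Res}_\infty\xi\,df_{i,d}=\xi_{i,d}$. Put $f=\sum(p'_{i,d}-p''_{i,d})f_{i,d}$ and
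$$\Omega=\exp(f)\,Z_v(\hat u+p'\cdot\xi-\xi)\,Z_v(\hat u+p''\cdot\xi+\xi)\,\omega.$$
Every coefficient of $\Omega$ in $\hbar,p',p''$ is a rational form with poles only at $a_1,a_2,a_3,\infty$. By Lemma 2 and (6), Lemma 1 applies with $\xi_0=\zeta/\sqrt{-E}$. It gives $\operatorname{Res}_\infty\Omega=0$, and hence
$$\sum_j\operatorname{Res}_{a_j}\Omega=0.\tag{7}$$

*Step 2: expansions at $a_j$.* Put $c_{j,0}=a_j$ and $\kappa_{j,0}=0$. The function $(\nabla+\kappa_{i,d})f_{i,d}$ has no finite poles. At infinity, $f_{i,d}=c_{i,d}/\zeta+O(\zeta^{-2})$. So this function equals $c_{i,d}\zeta/E+\mathrm{const}$. Solving in powers of $t$ at $a_j$ gives
$$f_{i,d}=\delta_{ij}\frac{t^{-d}}d+k_{i,d}+F^j_{i,d},\qquad F^j_{i,d}=\frac1E\sum_{d'\ge0}\frac{c_{i,d}c_{j,d'}\,t^{d'}}{\kappa_{i,d}+\kappa_{j,d'}},\tag{8}$$
where the constant $k_{i,d}$ is independent of $j$.

At $a_j$ we have $Y_{j+1}=-Y_{j-1}=E/w_j$. This determines the leading term of $\omega$, and integrating (6) gives
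$$\omega=-\frac{(-1)^{N_{j+1}}}E\,t^{N_j}\exp(H_j)\,dt,\qquad H_j=-\frac1E\sum_{\substack{d,d'\ge0\\d+d'>0}}\frac{c_{j,d}c_{j,d'}\,t^{d+d'}}{\kappa_{j,d}+\kappa_{j,d'}}.\tag{9}$$

*Step 3: comparison.* Expanding the quadratic expression $\Phi_v$ gives
$$\begin{aligned}&\Phi_v(\hat u-a_j;p'-[t]_j)+\Phi_v(\hat u+a_j;p''+[t]_j)\\&\qquad=\Phi_v(\hat u;p')+\Phi_v(\hat u;p'')+\sum_{i,d}(p'_{i,d}-p''_{i,d})F^j_{i,d}+H_j.\end{aligned}$$
Together with (5), (8) and (9), this shows that near $a_j$,
$$\Omega=C\,(-1)^{N_{j+1}}t^{N_j}\,\Gamma_j^+(t)\tau_v(n'-\mathbf e_j;p')\,\Gamma_j^-(t)\tau_v(n''+\mathbf e_j;p'')\,dt,$$
with $C$ invertible and independent of $j$ and $t$. Since $|N|$ is even, multiplying the three signs by $(-1)^{N_2}$ gives $1,\ (-1)^{N_1},\ (-1)^{N_1+N_2}$. Thus (7) is (1). ∎

## 5. Gluing and the proof of Theorem A

Direct substitution in (1) shows that the following operations preserve tau functions:

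- multiplying tau functions in disjoint sets of components, listed one set after the other;
- multiplying by a character of the charge lattice;
- exchanging adjacent components $i,j$ and multiplying by $(-1)^{n_in_j}$.

For components $1,2$ and a formal variable $y$, define the contraction
$$\langle F\rangle_y=\exp\Big(-\sum_dd\,(-y^2)^d\,\partial_{p_{1,d}}\partial_{p_{2,d}}\Big)F\,\Big|_{p_1=p_2=0}.$$

**Lemma 4.** *If $\tau$ is a tau function, so is $\tilde\tau(n)=\sum_{k\in\mathbb Z}y^{k^2}\langle\tau(k,-k,n)\rangle_y$.*

*Proof.* For $t\bar t=-y^2$ we have
$$\langle\Gamma_1^\pm(t)F\rangle_y=\langle\Gamma_2^\pm(\bar t)F\rangle_y.\tag{10}$$
Indeed, for $F=\exp\sum(\alpha_dp_{1,d}+\beta_dp_{2,d})$ both sides equal $\langle F\rangle_y\exp\big(\mp\sum(\alpha_dt^d+\beta_d\bar t^d)\big)$. This proves (10) for monomials. Give $p_{j,d}$ degree $d$. A monomial of degrees $(i,j)$ in $(p_1,p_2)$ contributes a multiple of $t^i\bar t^j$. So (10) holds for all power series $F$, as an identity of power series in $t,\bar t$.

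Take (1) with charges $(k',-k',n')$ and $(k'',-k'',n'')$. Contract both factors, multiply by $y^{k'^2+k''^2}$, and sum over $k',k''$. The terms with $j\ge3$ give (1) for $\tilde\tau$. We show that the other terms cancel.

Put $h=k''-k'+1$ and
$$P=\langle\Gamma_1^+(t)\tau(k'-1,-k',n')\rangle_y\,\langle\Gamma_1^-(t)\tau(k''+1,-k'',n'')\rangle_y.$$
The term $j=1$ indexed by $(k',k'')$ is $y^{k'^2+k''^2}[t^0](t^hP)$. By (10), the term $j=2$ indexed by $(k'-1,k''+1)$ is
$$(-1)^{h-1}y^{k'^2+k''^2+2h}[t^0](\bar t^{-h}P).$$
Since $\bar t^{-h}=(-1)^hy^{-2h}t^h$, these two terms cancel. ∎

**Lemma 5.** *The series $G(u;p)$ is obtained from $\prod_vV_v(u|_v;p)$ by applying $\langle\cdot\rangle_{y_e}$ to the two flags of every interior edge $e$.*

*Proof.* Virtual localization [GP, Liu] expresses the invariants as sums over graphs, weighted by inverse automorphism numbers, with these contributions.

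- A vertex over $v$ contributes the integral of $\prod h_g(w_j)/E$ times its insertions.
- A half-edge of degree $d$ and weight $w$ inserts $E/(w/d-\psi)$.
- An edge contributes $1/d$ times the ratio of the Euler classes of $H^1$ and of the moving part of $H^0$ of the pulled-back tangent bundle.

Unstable vertices are covered by the conventions
$$\int_{\overline{\mathcal M}_{0,1}}\frac1{1-\kappa\psi}=\frac1{\kappa^2},\qquad \int_{\overline{\mathcal M}_{0,2}}\frac{u(\psi_1)}{1-\kappa\psi_2}=\frac{u(-1/\kappa)}\kappa.$$
These give exactly the terms of $\Phi_v$ that involve an inner flag. The remaining terms of $\Phi_v$ are included in the definition of $G$.

Consider an edge of degree $d$ over $C_e$, with weight $w=w_1$ at $v$. Primes refer to the other end. Assume that the normal summand of degree $\gamma_e$ has weight $w_2$ at $v$. The other case changes $b_{1,d}$ at each end by $(-1)^{d-1}$ and gives the same answer.

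The tangent direction contributes $(-1)^dd!^2(w/d)^{2d}$ to the denominator. For $\gamma_e\ge0$, the normal weights are $w_2-iw/d$ with $0\le i\le\gamma_ed$ in $H^0$, and $w_3+iw/d$ with $0<i<(\gamma_e+2)d$ in $H^1$. Their ratio is
$$(-1)^{\gamma_ed-1}\prod_{i=1}^{d-1}\Big(w_2+\frac{iw}d\Big)\Big(w_2-\gamma_ew-\frac{iw}d\Big)=(-1)^{\gamma_ed-1}(d-1)!^2\Big(\frac wd\Big)^{2d-2}b_{1,d}b'_{1,d}.$$
The same formula holds for $\gamma_e=-1$. So the edge and its two half-edges contribute
$$d\,(-1)^{(\gamma_e+1)d}Q^{d[C_e]}\,\xi_{1,d}(\psi)\xi'_{1,d}(\psi')=d\,(-y_e^2)^d\,\xi_{1,d}(\psi)\xi'_{1,d}(\psi').$$
Finally, $(-1)^{g-1}\hbar^{2g-2+n}$ is the product of the corresponding vertex factors and a factor $-1$ for each edge. Wick's formula gives the claim. ∎

**Proof of Theorem A.** By Proposition 3, $\prod_v\tau_v$ is a tau function whose components are all the flags, listed triangle by triangle. Reorder them so that the two flags of each interior edge are adjacent, with the legs last and in their given order. This multiplies the function by $(-1)^{S(n)}$, where $S(n)=\sum n_\varphi n_{\varphi'}$ runs over the inverted pairs.

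We claim that $m\mapsto(-1)^{S(n(m))}$ is a character of $M$. For an ordering $o$ of the flags, put
$$B_o(m,m')=\sum_{\varphi'\text{ before }\varphi}n_\varphi(m)\,n_{\varphi'}(m').$$
Modulo 2, the polarization of $S(n(m))$ is the sum of the forms $B_o$ for our two orderings. Each ordering is a concatenation of closed paths. By telescoping, both forms equal $\sum_\varphi n_\varphi(m)\,m'_{\mathrm{tail}(\varphi)}$. This proves the claim.

Because $\Delta$ is simply connected, the vectors $n(m)$ are exactly the integer vectors that sum to zero around each triangle and across each interior edge. They form a saturated sublattice isomorphic to $M$. Hence $\chi(m)(-1)^{S(n(m))}$ extends to a character of the whole charge lattice.

Multiply by this character and apply Lemma 4 at every interior edge. By (4) and Lemma 5, the resulting tau function is $\sum_{\partial m=n}\chi(m)W(m)G(u+D_m;p)$. ∎

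## 6. Proof of Theorem B

**(i)** Among degree zero correlators with at least one insertion and no descendants, only $(g,n)=(0,3)$ and $(1,1)$ can be nonzero. The divisor equation therefore gives
$$G(D_m;0)=\mathrm{const}\cdot\chi_1(m)\,q^{-\frac16\int D_m^3}\,Z(Qq^{D_m}),$$
where $\chi_1$ is the character coming from $(1,1)$. So, up to a constant, $\mathcal T(n)$ is the tau function of Theorem A at $u=p=0$ with character $\chi/\chi_1$.

In (1) take $n'=n+\mathbf e_i+\mathbf e_j+\mathbf e_k$, $n''=n+\mathbf e_l$ and $p'=p''=0$. Only the components $i,j,k$ have poles. These poles are simple and carry the signs $+,-,+$. This is (i).

**(ii)** Different $m$ give different monomials $\chi(m)$, so $\mathcal T(n)\ne0$ whenever $|n|=0$. By property 3 of the Abel map, (i) is the cluster exchange relation for the variables $\mathcal T(\mathbf d(f))$. Their alternating products $\mathsf X_f$ therefore obey the $\mathsf X$-mutation rule. It remains to prove periodicity and compute the product.

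*Quasi-periodicity.* Let $\lambda$ be linear. We claim that
$$\mathcal T(n+\partial\lambda)=g_\lambda(n)\mathcal T(n),\qquad g_\lambda(n)=C_\lambda\,\chi_\lambda(n)\,q^{\frac{\bar\lambda}2\sum_\ell n_\ell^2/w_\ell},\tag{11}$$
for a constant $C_\lambda$ and a character $\chi_\lambda$ of $\mathbb Z^L$.

When $n_1+n_2+n_3=0$, we have $(\sum n_ja_j)^2/E=-\sum n_j^2/w_j$, since these binary quadratic forms agree on the three lines $n_j=0$. Sum over triangles and use (4). The inner flags cancel in pairs, leaving
$$\int D_m^2=-\sum_\ell n_\ell(m)^2/w_\ell.$$
Replacing $m$ by $m+\lambda$ does not change $Z(Qq^{D_m})$. So it multiplies the summand of $\mathcal T$ by a constant, by the quadratic factor in (11), and by the character
$$m\longmapsto q^{-\frac12\bar\lambda^2\int D_m}\prod_ey_e^{2n_e(m)n_e(\lambda)}.$$
We must show that this character depends only on $\partial m$. Let $m$ be the indicator function of an interior point $\alpha$.

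The surface $D_\alpha$ is compact, so $\int D_\alpha=0$ for degree reasons. For a toric curve $C_e\subset D_\alpha$, adjunction gives $y_e^2=(-1)^{K_{D_\alpha}\cdot C_e}Q^{[C_e]}$, which is multiplicative in the curve class. The divisor $\sum_{e=\alpha\alpha'}\lambda(\alpha'-\alpha)C_e$ on $D_\alpha$ is principal. Hence the character is trivial on $m$, and (11) follows.

*Periodicity.* The function $g_\lambda$ is a product of functions of the individual $n_\ell$. By property 1,
$$g_\lambda(\mathbf d(f))\,g_\lambda(\mathbf d(f'))=g_\lambda(\mathbf d(\mathsf w))\,g_\lambda(\mathbf d(\mathsf b)).$$
By property 2, a deck translation thus changes the edge weights by a gauge transformation at the vertices. So the $\mathsf X_f$ are periodic.

*The product.* Choose paths from a white vertex $\mathsf w$ to its translates by the coordinate functions $\lambda_1,\lambda_2$. Their commutator loop bounds a 2-chain that projects to the fundamental class of the torus. The alternating product of weights along this loop is therefore $(\prod\mathsf X_f)^{\pm1}$. By the gauge transformation above, it also equals $R(\mathbf d(\mathsf w))^{\pm1}$, where
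$$R(n)=\frac{g_{\lambda_2}(n+\partial\lambda_1)\,g_{\lambda_1}(n)}{g_{\lambda_1}(n+\partial\lambda_2)\,g_{\lambda_2}(n)}=R(0)\,q^{\sum_\ell n_\ell\bar\nu_\ell/w_\ell},\qquad \nu_\ell=n_\ell(\lambda_1)\lambda_2-n_\ell(\lambda_2)\lambda_1.$$
Equation (11) and $\mathcal T\ne0$ give $R(0)=1$. The linear function $\nu_\ell$ is constant along the leg $\ell$ and is larger by 1 at the opposite vertex of its triangle. Restricting $D_{\nu_\ell}$ to that fixed point gives $\bar\nu_\ell=w_\ell$.

Thus $R(n)=q^{|n|}$. Since $|\mathbf d(\mathsf w)|=-1$, the product is $q^{\pm1}$. ∎

## 7. Proof of Theorem C

### 7.1. Bilinear identities

The polygon has no interior points, so Theorem A with $\chi=1$ reads $\tau(\partial m)=W(m)G(u+D_m)$. Let $J_a$ and $J_b$ be the sets of bottom and top legs. For $J\in\{\emptyset,J_a,J_b\}$, define $m_J\in M$ and $\sigma_J$ by
$$\partial m_J=\sum_{j\in J}(\mathbf e_j-\mathbf e_-),\qquad \sigma_J=D_{m_J}.$$
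Put $h=\bar\lambda_2$. We have $\partial\lambda_2=\mathbf e_+-\mathbf e_-$ and $m_{J_a}-m_{J_b}=\lambda_1+(a-b)\lambda_2$. Hence
$$\sigma_{J_a}-\sigma_{J_b}=(a+\mu)h.\tag{12}$$

Number the legs starting from $+$. In (1) take $n'=\mathbf e_+$ and $n''=-\mathbf e_++\partial(k\lambda_2+m_J)$, and set the times of the horizontal legs to zero. These legs have $N_j\ge0$, so they contribute no residue.

Every interior edge joins the two rows. Therefore
$$\frac{W(\lambda_2)\,W((k-1)\lambda_2+m_J)}{W(k\lambda_2+m_J)}$$
is $(\prod y_e^2)^{1-k}$ times a monomial independent of $k$. With the sign from (1), the dependence on $k$ becomes $\gamma^{1-k}$. It is cancelled by the change $t\mapsto t/\gamma$ that accompanies $p_{-,d}=\gamma^{-d}\bar p_d$. We obtain
$$\begin{aligned}&\operatorname{Res}\,t^{k-2}\,\Gamma_+^+\mathcal G(u)\otimes\Gamma_+^-\mathcal G(u+\sigma_J+kh)\,dt\\&\quad=c_J\operatorname{Res}\,t^{-k-|J|}\,\Gamma_-^+\mathcal G(u+h)\otimes\Gamma_-^-\mathcal G(u+\sigma_J+(k-1)h)\,dt.\end{aligned}\tag{13}$$
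Here $\Gamma_+^\pm$ acts on $p$, $\Gamma_-^\pm$ acts on $\bar p$, and the two factors have independent times. The constant $c_J$ is a signed monomial, and $c_\emptyset=1$. For $J=\emptyset$, (13) is the bilinear identity of the 2D Toda hierarchy [UT].

### 7.2. The Lax operators

Define coefficients by
$$\sum s_it^i=\frac{\mathcal G(u;p-[t],\bar p)}{\mathcal G(u;p,\bar p)},\qquad \sum\bar s_it^i=\frac{\mathcal G(u+h;p,\bar p-[t])}{\mathcal G(u;p,\bar p)}.$$
Define $s_i^*,\bar s_i^*$ in the same way with the signs of $h$ and $[t]$ reversed. Put
$$S=\sum s_i\Lambda^{-i},\quad \bar S=\sum\bar s_i\Lambda^i,\quad S^*=\sum\Lambda^{-i}s_i^*(u+h),\quad \bar S^*=\sum\Lambda^i\bar s_i^*(u+h).$$
The Lax operators and their powers are $L_1^\rho=S\Lambda^\rho S^{-1}$ and $L_2^\rho=\bar S\Lambda^{-\rho}\bar S^{-1}$.

Let a subscript $J$ denote the substitution $u\mapsto u+\sigma_J$. Set the two sets of times equal in (13), and divide by $\mathcal G(u)\mathcal G(u+\sigma_J+kh)$. The result is the coefficient of $\Lambda^{k-1}$ in
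$$SS_J^*=c_J\,\bar S\Lambda^{-|J|}\bar S_J^*.$$
For $J=\emptyset$, the left side is $1+O(\Lambda^{-1})$ and the right side has no negative powers. So $S^*=S^{-1}$ and $\bar S^*=\bar S^{-1}$. For general $J$, it follows that
$$P_J:=SS_J^{-1}=c_J\,\bar S\Lambda^{-|J|}\bar S_J^{-1}$$
is a polynomial in $\Lambda^{-1}$ of degree at most $|J|$ with constant term 1.

By (12), $S_{J_a}=\Lambda^{a+\mu}S_{J_b}\Lambda^{-a-\mu}$, and likewise for $\bar S$. Put
$$A=\Lambda^{-\mu}P_{J_a}\Lambda^{a+\mu},\qquad B=P_{J_b}.$$
The first expression for $P_J$ gives $\Lambda^\mu AB^{-1}=L_1^{a+\mu}$. The second gives $BA^{-1}\Lambda^{-\mu}=(c_{J_b}/c_{J_a})L_2^{b+\mu}$. As in [BCRR], $B^{-1}$ is expanded in $\Lambda^{-1}$ and $A^{-1}$ in $\Lambda$. This proves the theorem for generic weights.

### 7.3. Specialization

It remains to show that the coefficients of $\mathcal G$ are regular at each integer $\mu\ge0$.

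Horizontal edges have weight $\pm h$. The edge from $(i,0)$ to $(j,1)$ has weight $\pm(\mu+b+i-j)h$. So all weights remain nonzero unless $\mu=0$ and the triangulation contains the edge from $(0,0)$ to $(b,1)$.

*Suppose all weights remain nonzero.* By Lemma 5, the only possible poles come from the terms $c_{i,d}c_{j,d'}/(\kappa_{i,d}+\kappa_{j,d'})$ of $\Phi_v$. By (8), each such term is $E$ times an expansion coefficient of $f_{i,d}$. These coefficients are Laurent polynomials in $w_1,w_2,w_3$, so there is no pole.

*In the remaining case,* the leg weights are still nonzero. The corresponding one-dimensional subtorus then fixes only the origin of the affinization of $X$. Its fixed loci in the spaces of stable maps are therefore proper, and all descendant invariants of classes in $H^*_{\mathbb T}(X)$ are regular at $\mu=0$. The terms $\Phi_v$ occurring in $\mathcal G$ are regular by inspection, since each involves a single leg.

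The insertion attached to an end leg $\ell$ is
$$\xi_{\ell,d}\,1_v=-\frac{b_{\ell,d}}{w_\ell^2}\cdot\frac{[v]}{1-\kappa_{\ell,d}z},$$
where $[v]=E\,1_v$ is the class of the fixed point. The triangle $v$ has one inner flag $\varphi$. At $\mu=0$, the ratio $w_\varphi/w_\ell$ is $(1-a)/a$ or $(1-b)/b$, so it lies in $(-1,0]$.

Consider a correlator with insertions $[v]/(1-\kappa_i\psi_i)$. Multiply it by $\prod_i\prod_{d'\le d_0}(1+\kappa_iw_{\varphi_i}/d')$, with $d_0$ large. The result is a polynomial in the $\kappa_i$. Its coefficients are regular, because the Taylor coefficients of the correlator are.

At $\kappa_i=d/w_\ell$, at most one factor for each $i$ vanishes when $\mu=0$. It has $d'=-dw_\varphi/w_\ell<d$, and so it divides
$$b_{\ell,d}=\pm\frac1{(d-1)!}\prod_{k=1}^{d-1}\Big(\frac{dw_\varphi}{w_\ell}+k\Big).$$
Thus every possible pole cancels. ∎
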